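\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}
\newcommand{\Kum}{\mathrm{Kum}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
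\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Multiple fibers in every codimension]{Multiple fibers and local sections of Lagrangian fibrations in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the multiple fibers, in every codimension, of all Lagrangian fibrations $f\colon X\to\P^n$ on hyper-K\"ahler manifolds of the four known deformation types. The multiplicities that occur are exactly the divisors of the divisibility of $f^*\cO(1)$ in the second cohomology lattice. Multiple fibers never occur in codimension two, nor in codimension less than $3(n-1)/4$.

For general fibrations of $\Kn$ or Kummer type, they are the only obstruction to local sections. For special fibrations this fails: we construct fibrations with a rational section, hence without multiple fibers, in which all components of some fiber have arbitrarily large multiplicity.
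\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Every fiber of an elliptic K3 surface has a reduced component, so the surface has local sections at every point of its base. This paper studies how much of this statement survives for a Lagrangian fibration $f\colon X\to B=\P^n$ of a compact hyper-K\"ahler manifold.

Such a fibration is flat. If the cycle of the fiber over $b\in B$ is $\sum a_j[X_j]$, we put
\[
m(b)=\gcd_j a_j,\qquad m^*(b)=\min_j a_j .
\]
The fiber is \emph{multiple} if $m(b)>1$, and $f$ has a local section at $b$ if and only if $m^*(b)=1$.

In codimension one the situation is understood. Campana, Kamenova and Verbitsky \cite{CKV} showed that $m=m^*$ there. Kim, Oguiso and Shinder \cite{KOS}, and independently Kamenova and Verbitsky \cite{KV}, showed that $m=1$ there and that the class $l=c_1(f^*\cO_B(1))$ is primitive. In higher codimension, Hellmann \cite{Hellmann} found fibers with multiplicities $8$ and $2$ on a tenfold of $\mathrm{K3}^{[5]}$ type.

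Our first result describes all multiple fibers for the known deformation types $\Kn$, $\Kum_n$, OG6 and OG10. Let $d\ge1$ be the \emph{divisibility} of $l$, defined by $q(l,\rH^2(X,\Z))=d\Z$, where $q$ is the Beauville--Bogomolov--Fujiki form. For $k\ge2$ put $B_k=\{b\in B: k\mid m(b)\}$.

\begin{theorem}[see Theorem \ref{thm:multiple}]\label{thm:intro-multiple}
Let $f\colon X\to\P^n$ be a Lagrangian fibration of a hyper-K\"ahler manifold of known type. Then $B_k$ is nonempty if and only if $k$ divides $d$. This never happens for OG6 and OG10. When nonempty, $B_k$ has pure codimension
\[
(n-1)\Big(1-\frac1{k^2}\Big)\ \text{ for }\Kn,\qquad
(n+1)\Big(1-\frac1{k^2}\Big)\ \text{ for }\Kum_n .
\]
\end{theorem}

Here $X$ need not be projective or general. In particular, the multiplicities that occur and the dimensions of their loci are deformation invariants of $f$. Since $d^2$ divides $n-1$, respectively $n+1$, we obtain the following strengthening of the theorem of \cite{KOS,KV} for these manifolds.

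\begin{corollary}\label{cor:codim}
The multiple fibers of $f$ lie in codimension at least $\max\{3,\,3(n-1)/4\}$. Codimension three occurs exactly when $d=2$ and $X$ is of type $\mathrm{K3}^{[5]}$ or $\Kum_3$.
\end{corollary}

Unlike \cite{KOS,KV}, we use the deformation type of $X$ in an essential way. It has been announced in \cite{Workshop} that every hyper-K\"ahler manifold with $b_2\ge5$ is of known type. Granting this, both statements hold whenever $b_2(X)\ge5$. None of our proofs uses that announcement.

\medskip

Our second result concerns local sections. We call $f$ \emph{general} if $\NS(X)\cap l^\perp=\Z l$. This means that $\rho(X)=1$, or that $\rho(X)=2$ and $X$ is projective, as in \cite[Corollary 1.2]{KOS}.

\begin{theorem}[see Theorems \ref{thm:general} and \ref{thm:counter}]\label{thm:intro-sections}\
\begin{enumerate}
\item A general Lagrangian fibration of type $\Kn$ or $\Kum_n$ has a local section at $b$ if and only if $m(b)=1$.
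\item For every odd $k\ge3$ there is a projective Lagrangian fibration of $\Kn$ type, $n=2k(k-1)+1$, which has a rational section and no multiple fibers, but has a fiber with $m^*(b)\ge k$.
\end{enumerate}
\end{theorem}

By (1), these general fibrations have local sections outside a subset of the codimension given in Corollary \ref{cor:codim}, and everywhere when $d=1$. By (2), the equality $m=m^*$ of \cite{CKV} fails by an unbounded amount in higher codimension. The examples are birational to fibrations with a regular section, so the existence of local sections is not a birational invariant.

\medskip

The strategy is as follows. The number $m(b)$ is the index of the generic fiber over a henselian local field, hence a birational invariant. For relative Picard varieties of curves on a surface we can therefore compute it without knowing the components of the fiber (\S\ref{sec:index}). In \S\ref{sec:Lagrangian} we reduce to this case, using degenerate twistor deformations, the Torelli theorem and specialization. The reduction follows Markman's description of Lagrangian fibrations of $\Kn$ type \cite{MarkmanLag} and Wieneck's work on the Kummer type \cite{Wieneck}. In \S\ref{sec:sections} the existence of a reduced component becomes the existence of a lattice point in a stability polytope, and the other components are studied through Hilbert schemes of non-reduced curves.

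\medskip

\noindent{\bf Conventions and Notation.}
We work over $\CC$ and assume $n\ge2$. Hyper-K\"ahler manifolds are compact, simply-connected and irreducible. Lagrangian fibrations have base $\P^n$. The \emph{index} of a variety over a field is the greatest common divisor of the degrees of its closed points. We will often use the following setup.

\begin{assumption}\label{as:BM}
$S$ is a projective K3 or abelian surface, and $H$ is a big and base-point-free line bundle whose class is $d$ times a primitive class. The integer $\chi$ is coprime to $d$, and $\delta=\chi+H^2/2$. We write $B=|H|=\P^n$ and $\cC\to B$ for the universal curve, with generic fiber $\cC_\eta$. If $S$ is a K3 surface, we put $P=\Pic^\delta(\cC_\eta)$. If $S$ is abelian, $P$ is the fiber over $0$ of the summation map $\Pic^\delta(\cC_\eta)\to S_\eta$.
\end{assumption}

Thus $H^2/2$ equals $n-1$ in the first case and $n+1$ in the second. Put $v=(0,H,\chi)$. For a $v$-generic polarization, let $M(v)$ be the moduli space of stable sheaves with Mukai vector $v$, or its Albanese fiber if $S$ is abelian. It is a hyper-K\"ahler manifold of type $\Kn$ or $\Kum_n$, and there is a Hodge isometry $\rH^2(M(v),\Z)\simeq v^\perp$, compatible with families \cite{Yoshioka}. The Fitting support gives a Lagrangian fibration $M(v)\to B$, the \emph{Beauville--Mukai system}. Its generic fiber is $P$, and its class $l$ is $\pm(0,0,1)$.

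\section{Computing the multiplicities in a linear system}\label{sec:index}

For a point $b$ of a smooth variety $B$, let $\cO_b$ be the henselian local ring and $K_b$ its fraction field. The following lemma is classical over a curve; see \cite{GLL} for much more general statements of this kind.

\begin{lemma}\label{lem:index}
Let $Y\to B$ be a flat proper morphism of smooth varieties. Then $m(b)$ is the index of $Y_{K_b}$. Moreover, a component of $Y_b$ of multiplicity $a$ gives a point of $Y$ with values in a regular local $\cO_b$-algebra that is finite and flat of degree $a$.
\end{lemma}

\begin{proof}
Write $[Y_b]=\sum a_j[Y_j]$. Through a general point of $Y_j$, take a smooth germ of dimension $\dim B$ transverse to $Y_j$. Its henselization is finite and flat of degree $a_j$ over $\cO_b$. This proves the second claim and shows that the index divides $m(b)$.

Conversely, a closed point of $Y_{K_b}$ of degree $e$ is defined over the function field of a connected \'etale neighborhood $U$ of $b$. Its closure $Z\subset Y_U$ is proper and generically finite of degree $e$ over $U$. The projection formula on the smooth variety $Y_U$ gives
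\[
e=Z\cdot[Y_b]=\sum a_j\,(Z\cdot Y_j).
\]
The numbers $Z\cdot Y_j$ are integers, so $m(b)$ divides $e$.
\end{proof}

\begin{theorem}\label{thm:curves}
In Assumption \ref{as:BM}, let $X\to B$ be any flat proper morphism from a smooth variety with generic fiber $P$. If $b\in B$ corresponds to the curve $C=\sum m_iC_i$, with $C_i$ distinct and integral, then
\[
m(b)=\gcd_i m_i .
\]
\end{theorem}

\begin{proof}
Put $k=\gcd m_i$ and $K=K_b$. By Lemma \ref{lem:index} we must show that $P_K$ has index $k$. The variety $\cC$ is a projective bundle over $S$, hence smooth. So the lemma also applies to $\cC\to B$, and $\cC_K$ has index $k$.

Let $K'/K$ be an extension of degree $e$ and let $p\in P(K')$. The obstruction to representing $p$ by a line bundle on $\cC_{K'}$ is a class $\alpha\in\mathrm{Br}(K')$, and $p$ is represented by an $\alpha$-twisted line bundle. The determinant of its cohomology is an $\alpha^{\chi}$-twisted line bundle on $\Spec K'$, so $\alpha^\chi$ is trivial. Hence $\chi p$ is represented by an honest line bundle. The norm of this bundle is a line bundle of degree $e\chi\delta$ on $\cC_K$, so $k\mid e\chi\delta$. Now $k$ divides $d$, and $d$ divides $H^2/2$ because the intersection form of $S$ is even. Thus $\chi$ and $\delta$ are coprime to $k$, and $k\mid e$.

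For the converse, Lemma \ref{lem:index} gives for each $i$ a point $x\in\cC(\cO_i)$, where $\cO_i$ is local and finite flat of degree $m_i$ over $\cO_b$. Let $K_i$ be its fraction field. If $S$ is a K3 surface, then $\cO(\delta x)$ is a point of $P(K_i)$. If $S$ is abelian, restriction to the curve followed by summation is an isogeny $\Pic^0(S)\to S$. It is \'etale and $\cO_i$ is strictly henselian, so $-\delta x\in S(\cO_i)$ is the image of some $\xi\in\Pic^0(S)(\cO_i)$. Then $\cO(\delta x)\otimes\xi$ is a point of $P(K_i)$. In both cases the index of $P_K$ divides every $m_i$.
\end{proof}

\begin{example}
Let $S$ be a K3 surface and $C$ a smooth curve of genus at least two on it. For $H=rC$ and $\chi$ coprime to $r$, the fiber over $rC$ has multiplicity exactly $r$. For rank two and genus two this agrees with \cite{Hellmann}. The same proof, applied to spectral curves, shows that the nilpotent cone of the Hitchin system of rank $r$ and coprime degree has multiplicity exactly $r$.
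\end{example}

\section{Multiple fibers in Lagrangian fibrations}\label{sec:Lagrangian}

Let $f\colon X\to B=\P^n$ be a Lagrangian fibration with symplectic form $\sigma$. We use the following known results.

\begin{enumerate}
\item[(F1)] The fibration deforms with $X$ along the locus in the Kuranishi space where $l$ stays of type $(1,1)$ \cite{Matsushita}.
\item[(F2)] The degenerate twistor deformation is a family of Lagrangian fibered hyper-K\"ahler manifolds $f_t\colon X_t\to B$, $t\in\CC$, with periods $\sigma+tl$. Every $f_t$ is isomorphic to $f$ locally over $B$ \cite{AR,SV}. So it has the same functions $m$ and $m^*$.
\item[(F3)] Two marked hyper-K\"ahler manifolds with the same period, in the same component of the moduli space, are bimeromorphic. In the projective case the birational map can be chosen to induce the markings up to the group generated by reflections in prime exceptional divisors. The closed movable cone is a fundamental chamber for this group \cite{Verbitsky,MarkmanSurvey}.
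\item[(F4)] If $X$ is of type $\Kn$ or $\Kum_n$, there is a Beauville--Mukai system $M(v)$ on a surface $S_0$ of Picard rank one, and a parallel transport operator $\rH^2(X,\Z)\to\rH^2(M(v),\Z)$ that matches the two classes $l$ \cite{MarkmanLag,Wieneck}.
\end{enumerate}

The two meanings of $d$ agree in (F4). Indeed, $(r,c,s)$ lies in $v^\perp$ if and only if $c\cdot H=r\chi$, and it pairs with $l$ to $\pm r$. Since $\rH^2(S_0,\Z)$ is unimodular, the possible values of $r$ are exactly the multiples of the divisibility of $H$.

We first dispose of the case $d=1$.

\begin{lemma}\label{lem:d1}
If $X$ is of known type and $d=1$, then $f$ has no multiple fibers. For OG6 and OG10 one always has $d=1$.
\end{lemma}

\begin{proof}
The class $l/d$ is an isotropic element of order $d$ in the discriminant group. The discriminant forms of OG6 and OG10 are those of $\langle-2\rangle^{\oplus2}$ and $A_2(-1)$, which have no nonzero isotropic elements. This proves the second claim.

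Each known type contains a fibration with $d=1$ and a rational section, given by the sheaves $\cO_C$. For $\Kn$ and $\Kum_n$, take $M(v)$ with $H$ primitive and $\delta=0$. For OG10 and OG6, take the symplectic resolution of the singular space $M(0,2H_0,-4)$, where $H_0^2=2$ and the surface is K3 or abelian, respectively \cite{PR}.

In all four cases the lattice contains two orthogonal hyperbolic planes, and the monodromy group contains all Eichler transvections \cite{MarkmanSurvey,MarkmanKum,MR,Onorati}. By Eichler's criterion these act transitively on primitive isotropic classes of divisibility one. Parallel transport of the class of the rational section thus gives $z\in\rH^{2n}(X,\Z)$ with $z\cdot l^n=1$. Every fiber has class $l^n$, so $m(b)=1$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $X$ be of type $\Kn$ or $\Kum_n$, and assume that $d\ge2$ or that $f$ is general. Then there are data as in Assumption \ref{as:BM}, an identification $B\simeq|H|$ and $t\in\CC$ such that $X_t$ is projective with generic fiber $P$. If $f$ is general, then $\rho(S)=1$ and $X_t\simeq M(v)$ over $B$.
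\end{proposition}

\begin{proof}
Identify $\rH^2(X,\Z)$ with $v^\perp$ by (F4), and let $T=H^\perp\subset\rH^2(S_0,\Z)$. Then $l^\perp=T\oplus\Z l$. After replacing $X$ by a suitable $X_t$, we have $\sigma\in T_\CC$. The complement of $T$ in $v^\perp$ has signature $(1,1)$ and consists of algebraic classes, so $X$ is projective by Huybrechts's criterion.

The period domain of $T$ has two components. Parallel transport preserves the orientation of positive three-spaces, and $l$ lies in the closure of the positive cone on both $X$ and $M(v)$. Hence $\sigma$ lies in the component $\Omega$ containing the period of $S_0$. By surjectivity of the period map for surfaces, $\sigma$ is the period of a marked deformation $(S,H)$ of $(S_0,H)$ with $H$ nef and big. If $d\ge2$, then $H$ is base-point-free by the theorems of Saint-Donat and Lefschetz. If $f$ is general, then $\rho(S)=1$, and $H$ is base-point-free since $n\ge2$.

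Let $\Delta\subset\Omega$ be a small very general disc centered at $\sigma$. It carries a deformation $(S_u,H)$ of $(S,H)$, and by (F1) a Lagrangian fibered deformation $\cX\to\P^n\times\Delta$ of $X$.

Suppose that $\rho(S_u)=1$, and let $M_u$ be the Beauville--Mukai system of $S_u$. The locus in $\Omega$ where $H$ is ample and $v$-generic is the complement of a locally finite union of hyperplanes, so it is connected. Hence $M_u$ and $\cX_u$ lie in the same component of the marked moduli space. They have the same period, so they are birational by (F3). The birational map preserves $l$, because $l$ is nef on both sides and an orbit of the reflection group meets the closed chamber only once. So it respects the fibrations. Both manifolds have Picard rank two, so a class pairing positively with $l$ is relatively ample on both, and the map is an isomorphism. If $f$ is general, taking $u=0$ finishes the proof.

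Otherwise we specialize. The varieties $P$ attached to the smooth curves in $|H|$ on the surfaces $S_u$ form a smooth family over an open subset of $\P^n\times\Delta$ that meets $\P^n\times0$. This family is pulled back from an algebraic one, so it has an irreducible projective compactification $\cM\to\P^n\times\Delta$. The fiber of $\cM$ over $0$ has a component $M_0$ of multiplicity one which is birational to a Beauville--Mukai system on $S$. In particular $M_0$ is not uniruled.

For very general $u$ the fibrations $\cX_u$ and $\cM_u$ are birational. The relative cycle space of $\cX\times_\Delta\cM$ has countably many components, each proper over $\Delta$. So after shrinking $\Delta$ and a finite base change, the graphs give a bimeromorphic map $\Phi\colon\cX\dashrightarrow\cM$ over $\Delta$. It covers a meromorphic family $g(u)$ of projective transformations of $\P^n$.

We conclude as in \cite{MM}. Since $\cX$ is smooth, every exceptional divisor over it is uniruled. Therefore $M_0$ is not exceptional, and $\Phi$ restricts to a birational map $X\dashrightarrow M_0$. Scale $g(u)$ so that it is a holomorphic matrix with $g(0)\neq0$. The composition $X\dashrightarrow M_0\to\P^n$ is dominant and equals $g(0)\circ f$. Hence $g(0)$ is invertible, and the generic fiber of $f$ is birational to $P$. Both are torsors under abelian varieties, so they are isomorphic.
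\end{proof}

We can now prove Theorem \ref{thm:intro-multiple} in a more precise form.

\begin{theorem}\label{thm:multiple}
Let $f\colon X\to\P^n$ be a Lagrangian fibration of a hyper-K\"ahler manifold of known type, and let $k\ge2$. If $k\nmid d$, then $B_k$ is empty. If $k\mid d$, then one of the following holds.
\begin{enumerate}
\item $X$ is of type $\Kn$, and $B_k$ is the image of an injective morphism from a projective space of dimension $(n-1)/k^2+1$.
\item $X$ is of type $\Kum_n$, and $B_k$ is the image of an injective morphism from $k^4$ disjoint projective spaces of dimension $(n+1)/k^2-1$.
\end{enumerate}
In both cases $m(b)=k$ at a general point of each component of $B_k$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:d1} we may assume that $d\ge2$, so $X$ is of type $\Kn$ or $\Kum_n$. By (F2), Proposition \ref{prop:reduction} and Theorem \ref{thm:curves}, the set $B_k$ consists of the curves in $|H|$ of the form $kC'$. It is therefore the injective image of the disjoint union of the linear systems $|H'|$ with $H'^{\otimes k}\simeq H$.

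Such a root exists if and only if $k\mid d$, and it is nef and big. On a K3 surface it is unique and $h^0(H')=H^2/2k^2+2$. On an abelian surface there are $k^4$ roots and $h^0(H')=H^2/2k^2$. This gives (1) and (2). The dimensions decrease strictly with $k$, which proves the last claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:codim}]
If $B_k$ is nonempty, then $H^2/2=ak^2$ for an integer $a\ge1$, and $B_k$ has codimension $a(k^2-1)$. This is at least $3(n-1)/4$. It is also at least $3$, with equality only if $a=1$ and $k=2$, that is, if $H^2/2=4$ and $d=2$.
\end{proof}

\section{Local sections}\label{sec:sections}

We keep Assumption \ref{as:BM} and suppose that $H$ is ample and $v$-generic. Let $C=\sum m_iC_i\in|H|$, and let $\cL$ be a line bundle on $C$ of degree $e_i$ on $C_i$. All multidegrees $(e_i)$ occur, and $\chi(\cL)=\chi$ if and only if $\sum m_ie_i=\delta$. In that case put
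\[
x_i=e_i-\delta\,\frac{H\cdot C_i}{H^2},\qquad\text{so that}\quad\sum m_ix_i=0 .
\]
The pure quotients of $\cL$ are its restrictions to the subdivisors $D=\sum a_iC_i$ of $C$, and $\chi(\cL|_D)=\sum a_ie_i-D^2/2$. Comparing slopes for $D$ and $C-D$, we find that $\cL$ is semistable, hence stable, if and only if
\begin{equation}\label{eq:stability}
\Big|\sum a_ix_i\Big|\le\tfrac12\,D\cdot(C-D)\qquad\text{for all }0\le D\le C .
\end{equation}

\subsection{General fibrations}
The next argument extends to non-reduced curves the usual construction of balanced multidegrees on nodal curves \cite{OS}.

\begin{theorem}\label{thm:general}
Let $f$ be a general Lagrangian fibration of type $\Kn$ or $\Kum_n$. If $m(b)=1$, then $m^*(b)=1$.
\end{theorem}

\begin{proof}
By (F2) and Proposition \ref{prop:reduction} we may assume that $X=M(v)$ and $\rho(S)=1$. Let $C=\sum_{i=1}^s m_iC_i$ correspond to $b$. The $m_i$ are coprime by Theorem \ref{thm:curves}, so there is a multidegree with $\sum m_ie_i=\delta$.

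Let $\epsilon_i$ be the standard basis of $\Z^s$. The vectors $u_j=m_j\epsilon_1-m_1\epsilon_j$, $j\ge2$, form a real basis of the hyperplane $\sum m_ix_i=0$. After adding an integral combination of them to $(e_i)$, we have $x=\sum t_ju_j$ with $|t_j|\le\frac12$. Since $\rho(S)=1$, all numbers $C_i\cdot C_j$ are positive. For $0\le D\le C$ we get
\[
2\Big|\sum a_ix_i\Big|\le\sum_{j\ge2}|m_ja_1-m_1a_j|
\le\sum_{j\ge2}\big(a_1(m_j-a_j)+a_j(m_1-a_1)\big)\le D\cdot(C-D).
\]
So $C$ carries a stable line bundle.

Line bundles on curves deform without obstruction, so the support map is smooth at this point. If $S$ is abelian, the action of $\Pic^0(S)$ shows that the map from the relative Picard space to $B\times S$ is smooth too, and it moves our line bundle into $M(v)$. In both cases $f$ has a local section at $b$.
\end{proof}

\subsection{Non-multiple fibers without reduced components}
The proof above used that $C$ has no negative components. To show that this matters, we bound the multiplicities of those components of a fiber that do not parametrize line bundles. The binomial coefficients in the proof also appear in the work of Hausel and Hitchin on the nilpotent cone \cite{HH}. Components of Hilbert schemes of non-reduced curves were studied by Luan \cite{Luan}.

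\begin{proposition}\label{prop:components}
Let $S$ be a K3 surface and $C=\sum m_iC_i\in|H|$. Let $r_i$ be the rank of $\rH^0(S,H)\to\rH^0(C_i,H)$. Let $W$ be a component of the fiber of $M(v)$ over $C$ whose general point $\cF$ is not a line bundle on $C$. Then the multiplicity of $W$ is at least $\min_i\min\{m_i,\,r_i+1\}$.
\end{proposition}

\begin{proof}
Suppose first that $\cF$ is not cyclic at the generic point of some $C_i$. Its minimal presentation there is a square matrix of size at least two whose entries vanish on $C_i$. Every first-order variation of the determinant then vanishes on $C_i$. So the differential of the support map has corank at least $r_i$ at $\cF$. It follows that the local ring of the fiber at the generic point of $W$ has embedding dimension at least $r_i$, hence length at least $r_i+1$.

Otherwise $\cF$ is invertible on $C$ outside a finite set. For $N\gg0$, a general map $\cF\to\cO_C(NH)$ is injective with finite cokernel. Thus $\cF\simeq I_{Z/C}(NH)$ for a subscheme $Z$ of some length $\ell$. Consider the morphism
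\[
(C',Z')\longmapsto I_{Z'/C'}(NH)
\]
from a neighborhood of $(C,Z)$ in $\Hilb^\ell(\cC/B)$ to $M(v)$. Its fiber over $\cF'$ is open in $\P\Hom(\cF',\cO_{C'}(NH))$. The sheaves
\[
\mathcal{H}om(\cF',\cO_{C'})\simeq\mathcal{E}xt^1_S(\cF',\cO_S(-C'))
\]
vary in a flat family and commute with base change, and their twists by $NH$ have no $\rH^1$. So the morphism is smooth. Looking at smooth curves $C'$, we see that its relative dimension is $\ell-n$. Consequently the multiplicity of $W$ equals that of an $\ell$-dimensional component $W'$ of $\Hilb^\ell(C)$ whose general ideal is not invertible.

The punctual Hilbert scheme of length $j$ on a smooth surface is irreducible of dimension $j-1$, and its general point is curvilinear \cite{Briancon}. Counting dimensions, we see that a general member of $W'$ is a disjoint union of general punctual subschemes, supported at general points of the curves $C_i$. Near one of these points we can choose coordinates in which $C=\{x^m=0\}$, with $m=m_i$, and the subscheme has ideal $(x^j,y)$, with $1\le j\le m$.

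Nearby subschemes of $S$ have ideals $(p(x),\,y-h(x))$, where $p$ is monic of degree $j$ and $\deg h<j$. They lie in $C$ exactly when $p$ divides $x^m$. Multiplication of monic polynomials of degrees $j$ and $m-j$ is a finite flat map of degree $\binom mj$. So the scheme of such $p$ has length $\binom mj$, and the multiplicity of $W'$ is the product of these binomial coefficients over the points of the support.

If $j=m$, the ideal is generated by $y$ on $C$ and is invertible. Hence $j<m$ at some point, and the corresponding factor is at least $m=m_i$.
\end{proof}

\begin{theorem}\label{thm:counter}
Let $S$ be an elliptic K3 surface whose Picard group is generated by a smooth fiber $E$ and a section $R$. For odd $k\ge3$, put
\[
C=kR+(3k-2)E,\qquad H=\cO_S(C),\qquad \delta=1 .
\]
Then $M(v)\to|H|$ is a Lagrangian fibration of $\Kn$ type with $n=2k(k-1)+1$. It has a rational section, so $m(b)=1$ for all $b$. Every component of the fiber over $C$ has multiplicity at least $k$.
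\end{theorem}

\begin{proof}
We have $H\cdot R=k-2$, $H\cdot E=k$ and $H^2=4k(k-1)$. So $H$ is ample, and it is base-point-free because $H\cdot E>1$. The integer $\chi=1-2k(k-1)$ is coprime to $H^2$, so every semistable sheaf is stable. As $k$ and $k-2$ are coprime, some line bundle on $S$ has degree one on the curves in $|H|$. This gives a rational section, and $m(b)=1$ by Lemma \ref{lem:index}.

We claim that $C$ carries no stable line bundle of degree one. Let $e_R$ and $e_E$ be the degrees of such a bundle on $R$ and $E$, so that
\begin{equation}\label{eq:degree}
k\,e_R+(3k-2)\,e_E=1 .
\end{equation}
Since $R\cdot(C-R)=k$, the inequality \eqref{eq:stability} for $D=R$ reads
\[
\Big|e_R-\frac{k-2}{4k(k-1)}\Big|\le\frac k2 ,
\]
and so $|e_R|\le(k-1)/2$. Reducing \eqref{eq:degree} modulo $k$ gives $2e_E\equiv-1$, and so $|e_E|\ge(k-1)/2$. Then the left side of \eqref{eq:degree} has absolute value at least $(k-1)^2>1$. This contradiction proves the claim.

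Thus Proposition \ref{prop:components} applies to every component of the fiber. The classes $H-R$ and $H-E$ are nef and big, so they have no $\rH^1$. The restriction maps to $R$ and $E$ are therefore surjective, of ranks $k-1$ and $k$. The multiplicities of $R$ and $E$ in $C$ are $k$ and $3k-2$, so the lower bound is $k$.
\end{proof}

\begin{remark}
The rational section identifies the generic fiber with $\Pic^0(\cC_\eta)$. Every $C'\in|H|$ is $1$-connected, so $\cO_{C'}$ satisfies \eqref{eq:stability} strictly for $0<D<C'$. Hence, for a generic polarization close to $H$, the sheaves $\cO_{C'}$ form a regular section of $M(0,H,-H^2/2)$. This manifold is birational over $|H|$ to the one in Theorem \ref{thm:counter}.
\end{remark}

\begin{remark}
At a multiple fiber, $m$ and $m^*$ can differ even for a general fibration. Let $S$ be a K3 surface with $\Pic(S)=\Z H_0$, and take $H=10H_0$, $\chi=1$ and $C=4C_1+6C_2$ with distinct $C_i\in|H_0|$. Then $m=2$ by Theorem \ref{thm:curves}. There is no line bundle of odd degree on $C$, and $r_i\ge3$, so $m^*\ge4$ by Proposition \ref{prop:components}.
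\end{remark}

\end{document}
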